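# Peculiar modules and the full link Floer complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Zibrowius's generalised peculiar modules from 4-ended tangles to tangles with any number of ends, and we prove a glueing formula for them. The full link Floer complex, with no variable set to zero, is the complex of morphisms between the invariants of two tangles. This is new already for four ends, where the known formula recovers only the hat version. We also show, by a separate and elementary argument, that the concordance invariant $\tau$ is preserved by Conway mutation.

## Introduction

### 0.1. Peculiar modules

A sphere transverse to a link $L$ cuts it into two tangles. One would like to compute the link Floer complex of $L$ from invariants of these pieces. For 4-ended tangles, Zibrowius [Z1] constructs a curved complex $\mathrm{CFT}^-(T)$ over an algebra $\mathcal A^-$, called the generalised peculiar module. Setting the variables $U$ to zero gives the peculiar module $\mathrm{CFT}^\partial(T)$. His Glueing Theorem [Z1, Theorems 3.7 and 5.9] computes $\widehat{\mathrm{HFL}}(L)$ from $\mathrm{CFT}^\partial$. A glueing formula for $\mathrm{CFT}^-$ is left open there, except for closures by trivial tangles.

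We prove such a formula, for any number of ends. To a sphere with $2n$ tangle ends we attach variables $p_{ij}$, where $0\le i\le n-1$ and $1\le j\le 2n$, and we put
$$U_j=\prod_i p_{ij},\qquad X_i=\prod_j p_{ij}.$$
These variables define a monomial algebra $\mathcal A$, which has no differential and no higher products. For $n=2$ it is $\mathcal A^-$.

**Theorem 0.1 (2.5).** *A $2n$-ended tangle $T$ in a homology ball has an invariant $\mathrm{CFT}^-(T)$, a curved complex over $\mathcal A$ up to homotopy equivalence. Its curvature is $\sum_i X_i+\sum U_jU_{j'}$, where the second sum runs over the pairs of ends joined by $T$. For $n=2$ it is the generalised peculiar module.*

### 0.2. The Glueing Theorem

**Theorem 0.2 (3.1).** *Let $T_1$ and $T_2$ be tangles in homology balls with the same $2n\ge4$ oriented ends. Let $L$ be the union of $T_2$ and the reversed mirror of $T_1$. Then*
$$\mathrm{CFL}^-(L)\simeq \operatorname{Mor}_{\mathcal A}\big(\mathrm{CFT}^-(T_1),\mathrm{CFT}^-(T_2)\big).$$
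*Here $L$ carries a basepoint at each tangle end and two on each closed tangle component, and every basepoint has its own variable. The equivalence is linear over all variables and preserves the relative $\delta$- and Alexander gradings.*

Identifying variables gives the usual complex. For a knot $K$, the right-hand side becomes $2^{n-1}$ shifted copies of the knot Floer complex of $K$ over $\mathbb F_2[U,V]$; see Corollary 5.1. Setting all $U$-variables to zero for $n=2$ recovers the morphism formula of [Z1], without bordered sutured theory. Theorem 3.1 also allows $T_2$ to have ends on further spheres, so the formula can be iterated.

The map in Theorem 0.2 counts holomorphic triangles. We wind one Heegaard diagram $N$ times against the other and show that the map is a quasi-isomorphism, modulo the variables, in a range of gradings that grows with $N$.

### 0.3. Mutation

In [Z1], the Glueing Theorem is applied to the mutation of certain pretzel tangles. Zibrowius later proved that relatively $\delta$-graded $\widehat{\mathrm{HFL}}$ is invariant under all Conway mutations [Z2]. This does not determine the behaviour of $\tau$, which depends on more than $\widehat{\mathrm{HFL}}$.

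**Theorem 0.3 (5.4).** *Conway mutant knots in $S^3$ have the same $\tau$ and the same $\upsilon=\Upsilon(1)$. More generally, this holds for every integer-valued concordance homomorphism $\phi$ that is independent of the string orientation and satisfies $|\phi|\le g_4$.*

The proof constructs a surface of genus one and does not use Theorem 0.2. It also gives a short proof of the mutation invariance of Rasmussen's invariant over every field, which is due to Kotelskiy, Watson and Zibrowius [KWZ]. We do not decide whether $\delta$-graded $\mathrm{HFK}^-$ is mutation invariant.

### 0.4. Similar work by other people

Petkova and Vértesi [PV] prove a pairing theorem for the hat version. Ozsváth and Szabó [OS4] prove one for any number of ends, over the quotient in which $UV=0$. Their pong algebra and its deformations [OS5] develop algebra for an unspecialised theory, and our winding strands resemble its generators. We are not aware of an earlier pairing theorem along spheres for the unspecialised complex. For torus boundaries there is Zemke's theory [Ze5].

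We borrow several ideas. Floer complexes with this many basepoints appear in the work of Alishahi and Eftekhary [AE]. Our triangle map is a version of the localised mirror functor of Cho, Hong and Lau [CHL]. The winding argument is modelled on the large surgery theorem [OS1, Ra]. The combination of triangles with 1- and 3-handle maps follows Zemke's treatment of connected sums [Ze3].

## 1. Preliminaries

We work over $\mathbb F=\mathbb F_2$. As in [Z1], differentials raise the $\delta$-grading by one.

### 1.1. Two algebraic lemmas

Let $R$ be a polynomial ring whose variables have positive degree, and let $\mathfrak m$ be the ideal they generate. A *curved complex* with curvature $W\in\mathfrak m$ is a graded free $R$-module with an endomorphism $\partial$ of degree one such that $\partial^2=W$. We require that there are finitely many generators below any given degree. If generators carry idempotents or Alexander gradings, all maps respect them.

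**Lemma 1.1.** *A degree-zero chain map between curved complexes of the same curvature is a homotopy equivalence if it is a quasi-isomorphism modulo $\mathfrak m$.*

*Proof.* Choose a homogeneous contraction of the mapping cone modulo $\mathfrak m$ and lift it to a map $h$. Then $\partial h+h\partial=1+\nu$, where $\nu$ commutes with $\partial$, has degree zero and has entries in $\mathfrak m$. Degrees are bounded below, so $\nu$ is locally nilpotent. Hence $h(1+\nu)^{-1}$ contracts the cone. ∎

**Lemma 1.2.** *Let $B$ be a complex of vector spaces with a homogeneous basis that is finite in each degree. Let $\lambda$ be a function from the basis to a totally ordered set which the differential does not increase. Let $\partial_0$ be the part of the differential that preserves $\lambda$. Suppose a partition of the basis gives a splitting $(B,\partial_0)=B'\oplus B''$ with $B''$ acyclic. Then there are a differential on $B'$ and a quasi-isomorphism $\pi\colon B\to B'$ that agrees with the projection up to terms lowering $\lambda$.*

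*Proof.* Choose a contraction of $(B'',\partial_0)$ that preserves $\lambda$, and apply the homological perturbation lemma to $\partial-\partial_0$. The resulting series are finite in each degree. ∎

### 1.2. Holomorphic curves

We use Lipshitz's cylindrical setting [Li] for multi-pointed Heegaard diagrams [OS2]. The $\alpha$-boundary of a domain runs from its initial to its final generator. We write $\mu$ for the Maslov index and $e$ for the Euler measure. Besides the standard invariance and associativity results, we need the following facts.

**Fact 1.3** ([OS2, Lemma 5.4 and Theorem 5.5]). *Each component of $\Sigma\smallsetminus\boldsymbol\alpha$ has index 2. These components are the only non-negative boundary degenerations of index 2 on the $\alpha$-side. If there is more than one component, each has an odd number of holomorphic representatives. The same holds for $\boldsymbol\beta$.*

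**Fact 1.4** ([Ze1, Proposition 5.2], [Ze2, Section 8], [Ze3, Section 6]). *Attach a tube to a possibly disconnected Heegaard diagram, away from its curves. Add two parallel meridians of the tube which meet in two points $\theta^+$ and $\theta^-$, so that the two thin bigons run from $\theta^+$ to $\theta^-$. If the necks are sufficiently stretched, then*
$$\mathbf x\mapsto\mathbf x\times\theta^+\qquad\text{and}\qquad \mathbf x\times\theta^-\mapsto\mathbf x,\quad \mathbf x\times\theta^+\mapsto0$$
*are homogeneous chain maps.*

The cited proofs compare curve counts over each homology class of the original diagram. So they do not depend on the number or position of its basepoints.

**Fact 1.5** ([Li, Sections 4 and 10], [MOS]).

(a) *A domain $\phi$ from $\mathbf x$ to $\mathbf y$ has index $\mu(\phi)=e(\phi)+n_{\mathbf x}(\phi)+n_{\mathbf y}(\phi)$.*

(b) *In a Heegaard triple with $d$ curves in each system, an embedded holomorphic curve with source $F$ in a triangle class $\psi$ satisfies $\mu(\psi)=\frac d2-\chi(F)+2e(\psi)$.*

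(c) *In a grid diagram, the non-negative domains of index one are the empty rectangles, and each has an odd number of holomorphic representatives.*

## 2. The invariant $\mathrm{CFT}^-$

### 2.1. Heegaard diagrams for tangles

**Definition 2.1.** Let $M$ be an oriented integer homology sphere with finitely many open balls removed, at least one. A *tangle* $T\subset M$ is a union of disjoint, oriented, properly embedded arcs. It meets each boundary sphere $S$ in a positive even number $2n(S)$ of *ends* $t_1,t_2,\dots$. These lie on a fixed oriented circle, the *equator* of $S$. The components of the equator minus the ends are the *sites* of $S$.

We encode a closed component by removing a small ball centred on it. A 2-ended boundary sphere thus plays the role of a pair of basepoints.

**Definition 2.2.** Choose a self-indexing Morse function on $M$ that attains its minimum along $\partial M$ and has no interior minima. Require that it has one maximum on each arc of $T$ and no other maxima, and that $T$ is a union of flow lines. We obtain a Heegaard surface $\Sigma$ with $\alpha$- and $\beta$-curves. Surgery on the $\alpha$-curves gives $\partial M$, so we may draw the equators on $\Sigma$.

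For each boundary sphere $S$, put $k=n(S)-1$ and proceed as follows.

- Replace the equator by $k$ parallel copies $e_1,\dots,e_k$ in a thin band, and add them to the $\alpha$-curves. We call the left side of the equator the top and number the copies from top to bottom.
- Replace each end $t_j$ by a short arc $\gamma_j$ that crosses each $e_i$ once and meets no other curve.
- Place basepoints $p_{0j},\dots,p_{kj}$ on the pieces of $\gamma_j$, from top to bottom.

The result $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ is a *Heegaard diagram for $T$*. We always assume that it is *admissible*, ie every non-zero periodic domain missing the basepoints has both signs.

Both $\Sigma\smallsetminus\boldsymbol\alpha$ and $\Sigma\smallsetminus\boldsymbol\beta$ have as many components as $T$ has arcs. So $|\boldsymbol\alpha|=|\boldsymbol\beta|$.

### 2.2. Peculiar algebras

**Definition 2.3.** Let $S$ have $2n$ ends and put $k=n-1$. Let $P_S=\mathbb F[p_{ij}]$, with $U_j$ and $X_i$ as in the introduction. Let $s$ and $s'$ be $k$-tuples of sites. A monomial $m=\prod p_{ij}^{m_{ij}}$ *goes from $s$ to $s'$* if, for each $i=1,\dots,k$, there is a path in the equator from $s_i$ to $s'_i$ that crosses every $t_j$ algebraically $m_{i-1,j}-m_{ij}$ times.

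The algebra $\mathcal A_S$ has one idempotent $\iota_s$ for each tuple $s$. The space $\iota_{s'}\mathcal A_S\iota_s\subset P_S$ is spanned by the monomials going from $s$ to $s'$, and the product is that of $P_S$.

Call a monomial *reduced* if no $U_j$ divides it. The reduced monomials from $s$ to $s'$ correspond bijectively to $k$-tuples of homotopy classes of paths. They form a basis of $\iota_{s'}\mathcal A_S\iota_s$ over $\mathbb F[U_1,\dots,U_{2n}]$.

Put $\delta(p_{ij})=1/n$, so that $\delta(U_j)=1$ and $\delta(X_i)=2$. The Alexander grading takes values in $H_1(M\smallsetminus T;\mathbb Q)$. It assigns to $p_{ij}$ the meridian at $t_j$ multiplied by $\pm1/n$, with sign $+$ at incoming ends and $-$ at outgoing ends.

### 2.3. Peculiar modules

Let $P_T$ and $\mathcal A_T$ be the tensor products of the $P_S$ and of the $\mathcal A_S$ over all boundary spheres. Put
$$W_T=\sum_S\sum_i X_i+\sum_{\text{arcs of }T}U_jU_{j'},$$
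where $j$ and $j'$ denote the two ends of an arc. The *weight* $\operatorname{wt}(\phi)$ of a domain is the monomial recording its multiplicities at the basepoints.

**Definition 2.4.** $\mathrm{CFT}^-(T)$ is the free $P_T$-module on $\mathbb T_{\boldsymbol\alpha}\cap\mathbb T_{\boldsymbol\beta}$, with differential
$$\partial\mathbf x=\sum_{\mathbf y}\ \sum_{\phi\in\pi_2(\mathbf x,\mathbf y),\ \mu(\phi)=1}\#\big(\mathcal M(\phi)/\mathbb R\big)\operatorname{wt}(\phi)\,\mathbf y .$$
The idempotent $s(\mathbf x)$ records the sites that $\mathbf x$ occupies on the circles $e_i$. The relative gradings are defined by
$$\delta(\mathbf y)+\delta(\operatorname{wt}\phi)=\delta(\mathbf x)+\mu(\phi),\qquad A(\mathbf y)+A(\operatorname{wt}\phi)=A(\mathbf x).$$

**Theorem 2.5.** *$\mathrm{CFT}^-(T)$ is a curved complex over $\mathcal A_T$ with curvature $W_T$. Its relatively graded homotopy type is an invariant of $T$.*

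*Proof.* The argument follows [Z1, Theorem 2.17]. Since $M$ is a punctured homology sphere, any two generators are connected by a domain. For the same reason, periodic domains are generated by the components of $\Sigma\smallsetminus\boldsymbol\alpha$ and $\Sigma\smallsetminus\boldsymbol\beta$. The weights of these components are the summands of $W_T$. They have $\delta$-degree 2 and Alexander degree 0, so the gradings are well defined by Fact 1.3. The gradings allow only finitely many weights in $\partial\mathbf x$, and admissibility then makes the sum finite.

The boundary of $\phi$ on $e_i$ is a path from $\mathbf x$ to $\mathbf y$, and $\gamma_j$ meets only the circles $e_i$. Hence $\operatorname{wt}(\phi)$ goes from $s(\mathbf x)$ to $s(\mathbf y)$.

Counting ends of moduli spaces of index 2 and using Fact 1.3 gives $\partial^2=W_T$. If $T$ is a single arc, then $W_T=0$ and this is the usual identity for knots.

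By Cerf theory, two diagrams for $T$ are related by isotopies, handleslides and stabilisations that avoid the arcs $\gamma_j$. No curve slides over a circle $e_i$. When a foot of a 1-handle crosses an equator, the circles $e_i$ slide one at a time over the corresponding $\alpha$-curve. These moves induce homotopy equivalences, defined by weighted counts of discs and triangles as in [OS2]. The maps and homotopies have entries in $\mathcal A_T$ for the same reason as $\partial$. ∎

If every boundary sphere is 2-ended, then $\mathrm{CFT}^-(T)$ is the multi-pointed link Floer complex $\mathrm{CFL}^-$ of the corresponding link. If one sphere is 4-ended and the others encode closed components, it is the invariant of [Z1], with $p_{0j}=p_j$ and $p_{1j}=q_j$. Our Alexander grading is half of the one used there.

## 3. Pairing tangles

### 3.1. The glueing formula

Let $T_1\subset M_1$ and $T_2\subset M_2$ be tangles. Identify a boundary sphere $S$ of $M_1$ with one of $M_2$, preserving the orientations, the equators and the oriented ends. Let $n=n(S)\ge2$ and $k=n-1$. Assume that all other boundary spheres of $M_1$ are 2-ended.

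Define a tangle $T=T_1^*\cup T_2$ as follows. Reverse the orientations of $M_1$ and $T_1$, and glue to $M_2$ along $S$. Fill the other boundary spheres of $M_1$ with trivial arcs. Finally, remove a small ball around the midpoint of each arc of $T_1$. The two ends on this new sphere inherit the $U$-variables of the ends of that arc.

Thus $R:=P_T$ is generated by the variables $U_1,\dots,U_{2n}$ of $S$ and by the variables of all other boundary spheres of $M_1$ and $M_2$. We write $\mathfrak m\subset R$ for the ideal they generate.

Put $C_r=\mathrm{CFT}^-(T_r)$. Then $\operatorname{Mor}_{\mathcal A_S}(C_1,C_2)$ is the free $R$-module on triples
$$u=(\mathbf x_1,\mathbf x_2,m),$$
where $\mathbf x_r$ is a generator of $C_r$ and $m\in P_S$ is a reduced monomial from the sites of $\mathbf x_1$ to those of $\mathbf x_2$. The triple stands for the map $\mathbf x_1\mapsto m\mathbf x_2$, and $\delta(u)=\delta(\mathbf x_2)-\delta(\mathbf x_1)+\delta(m)$. The differential is $f\mapsto\partial f+f\partial$. Its square is $W_{T_1}+W_{T_2}=W_T$.

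**Theorem 3.1 (Glueing Theorem).** *There is a homotopy equivalence of relatively graded curved complexes over $\mathcal A_T$,*
$$\mathrm{CFT}^-(T_1^*\cup T_2)\simeq\operatorname{Mor}_{\mathcal A_S}\big(\mathrm{CFT}^-(T_1),\mathrm{CFT}^-(T_2)\big).$$

We construct the map in this section and prove that it is an equivalence in the next.

### 3.2. A Heegaard triple

Divide $S$ into two caps and an annulus
$$Z=\mathbb R/\mathbb Z\times[-1,1]$$
with oriented coordinates $(t,h)$. The equator is $\{h=0\}$, and the ends lie at positions $t_j\in(0,1)$. The circles $\mathbf e=\{e_1,\dots,e_k\}$ are horizontal, at heights $h_1>\dots>h_k$, and the arcs $\gamma_j$ are vertical.

Choose diagrams $(\Sigma_r,\boldsymbol\alpha_r\cup\mathbf e,\boldsymbol\beta_r)$ for $T_r$, where $\boldsymbol\alpha_r$ denotes all $\alpha$-curves other than $\mathbf e$. Move the feet of all 1-handles on $S$ into a small disc $D_r$, with $D_1$ in the upper cap and $D_2$ in the lower cap. Then $\Sigma_r=(S\smallsetminus D_r)\cup H_r$ for a surface $H_r$ containing $\boldsymbol\alpha_r$. We may assume that $\boldsymbol\beta_1$ misses $D_2$ and that $\boldsymbol\beta_2$ misses $D_1$.

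By finger moves we arrange the following.

- **(A)** Every component of $\Sigma_r\smallsetminus\boldsymbol\beta_r$ meets every component of $H_r\smallsetminus\boldsymbol\alpha_r$.
- **(B)** In each cap, outside $D_1\cup D_2$, every component of $\Sigma_1\smallsetminus\boldsymbol\beta_1$ meets every component of $\Sigma_2\smallsetminus\boldsymbol\beta_2$.
- **(C)** Both $C_1$ and $C_2$ have at least one generator.

After making $Z$ thinner, the curves $\boldsymbol\beta_1$ and $\boldsymbol\beta_2$ meet $Z$ in vertical segments. We take their positions to be distinct from each other, from $0$ and from the $t_j$.

Now fix an integer $N\ge1$ and apply the diffeomorphism $(t,h)\mapsto(t+Nh,h)$ of $Z$ to $\boldsymbol\beta_1$. We keep the band containing $\mathbf e$ and the $\gamma_j$ much thinner than $1/N$. The diagram for $T_1$ changes only by a diffeomorphism, so $C_1$ is unchanged.

Let $\Sigma=(S\smallsetminus(D_1\cup D_2))\cup H_1\cup H_2$. Let $\boldsymbol\alpha_r'$ be a small translate of $\boldsymbol\alpha_r$, such that each curve bounds two *thin bigons* with its translate. Put
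$$\Theta=\boldsymbol\alpha_1\cup\mathbf e\cup\boldsymbol\alpha_2,\qquad \Lambda_1=\boldsymbol\beta_1\cup\boldsymbol\alpha_2',\qquad \Lambda_2=\boldsymbol\alpha_1'\cup\boldsymbol\beta_2 .$$
A region of this triple diagram is *outer* if it is contained neither in $Z$ nor in a thin bigon. The difference of the two thin bigons along a curve is a *thin periodic domain*.

**Lemma 3.2.** *$(\Sigma,\Lambda_1,\Lambda_2)$ is a Heegaard diagram for $T$.*

*Proof.* Place the reversed Morse function of $M_1$ below that of $M_2$. The index 2 critical points in $-M_1$ flow to $D_1$, and the index 1 critical points in $M_2$ flow to $D_2$. These discs are disjoint, so we can exchange the heights of the two sets of critical points. The middle level is then $\Sigma$, with attaching curves $\Lambda_1$ and $\Lambda_2$. The former maxima on $T_1$ are now minima, and removing them creates the new boundary spheres. The filled spheres contribute maxima. The tangle remains a union of flow lines. ∎

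We write $\mathrm{CF}_N$ for the complex of this diagram. The next lemma shows in particular that the diagram is admissible.

**Lemma 3.3.** *Triply periodic domains are generated by the thin periodic domains and the components of $\Sigma\smallsetminus\Theta$, $\Sigma\smallsetminus\Lambda_1$ and $\Sigma\smallsetminus\Lambda_2$. If such a domain misses all basepoints and is non-negative on the outer regions, then it is a combination of thin periodic domains.*

*Proof.* Let $Q$ be triply periodic. After subtracting thin periodic domains, its boundary involves no $\boldsymbol\alpha_r'$.

We have $H_1(\Sigma)=H_1(\Sigma_1)\oplus H_1(\Sigma_2)$, and the circles $e_i$ are null-homologous. The spans of $\boldsymbol\alpha_r$ and $\boldsymbol\beta_r$ in $H_1(\Sigma_r)$ intersect trivially, because $M_r$ is a punctured homology sphere. So the $\boldsymbol\beta_r$-part of $\partial Q$ is null-homologous. Hence
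$$Q=f_1+f_2+f,$$
where $f_r$ is locally constant off $\boldsymbol\beta_r$ and $f$ is locally constant off $\Theta$. This proves the first claim.

Now suppose $Q$ misses the basepoints and is non-negative on the outer regions. Both $f_r$ are constant along $\gamma_j$. So $f$ takes a single value on the $n$ components of $\Sigma\smallsetminus\Theta$ that meet $Z$, and we normalise this value to $0$.

By (B), $\min f_1+\min f_2\ge0$. On each $\gamma_j$ we have $f_1+f_2=0$, so both functions attain their minimum there.

Any other component of $\Sigma\smallsetminus\Theta$ lies in some $H_r$, and $Q-f_r$ is constant on it. By (A), this constant is at least $-\min f_r$. Since $Q$ vanishes at the basepoints in this component, $f_r$ attains its minimum at them.

Every component of $\Sigma_r\smallsetminus\boldsymbol\beta_r$ contains a basepoint. So $f_1$ and $f_2$ are constant, with sum zero. Then $Q=f$ vanishes at a basepoint in each component of $\Sigma\smallsetminus\Theta$, and so $Q=0$. ∎

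### 3.3. The pairing map

The diagram $(\Sigma,\Theta,\Lambda_1)$ is obtained from the diagram for $T_1$ by adding spheres with basepoints and then one tube for each curve of $\boldsymbol\alpha_2$. The diagram $(\Sigma,\Theta,\Lambda_2)$ is obtained from the diagram for $T_2$ in the same way. By Fact 1.4 we have chain maps
$$\eta_1\colon C_1\to\mathrm{CF}(\Theta,\Lambda_1),\qquad \eta_2\colon\mathrm{CF}(\Theta,\Lambda_2)\to C_2 .$$
The first adds the points $\theta^+$ on all tubes. The second takes the coefficient of the points $\theta^-$.

Let
$$F\colon \mathrm{CF}(\Theta,\Lambda_1)\otimes\mathrm{CF}_N\to\mathrm{CF}(\Theta,\Lambda_2)$$
count holomorphic triangles of index zero with their weights. The almost complex structures at the three ends may be chosen independently. Define
$$\Phi_N(g)=\eta_2\circ F(\eta_1(-)\otimes g).$$

**Lemma 3.4.** *$\Phi_N$ is a well-defined homogeneous chain map $\mathrm{CF}_N\to\operatorname{Mor}_{\mathcal A_S}(C_1,C_2)$ over $\mathcal A_T$.*

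*Proof.* Each generator of the group of triply periodic domains in Lemma 3.3 has index equal to the $\delta$-degree of its weight, and has Alexander degree zero. So $\Phi_N$ is homogeneous. The second claim of that lemma then shows that the sums are finite.

The boundary of a triangle on $e_i$ is a path from $\mathbf x_1$ to $\mathbf x_2$. So its weight on $S$ goes from the sites of $\mathbf x_1$ to those of $\mathbf x_2$. The same reasoning applies to the other boundary spheres.

Boundary degenerations have index at least 2. Hence moduli spaces of triangles of index one end only by breaking off a strip. So $F$ is a chain map, and therefore so is $\Phi_N$. ∎

Fix the gradings on $C_1$ and $C_2$ once and for all. Let $\delta_N$ be the lift of the relative $\delta$-grading on $\mathrm{CF}_N$ for which every triangle class $\psi$ with corners $\mathbf x_1\times\theta^+$, $g$ and $\mathbf x_2\times\theta^-$ satisfies
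$$\delta(\mathbf x_2)+\delta(\operatorname{wt}\psi)=\delta(\mathbf x_1)+\delta_N(g)+\mu(\psi).$$
Then $\Phi_N$ has degree zero.

## 4. Proof of the Glueing Theorem

### 4.1. Strands and flat triangles

A *strand* is a pair $(a,b)$, where $a\in(0,1)$ is the position of a $\boldsymbol\beta_1$-segment and $b\in\mathbb R$ lifts the position of a $\boldsymbol\beta_2$-segment.

A basis element $u=(\mathbf x_1,\mathbf x_2,m)$ determines strands $(a_i,b_i)$ for $i=1,\dots,k$, by lifting its path on $e_i$. Thus
$$m_{i-1,j}-m_{ij}=c_{ij}:=\lfloor b_i-t_j\rfloor-\lfloor a_i-t_j\rfloor. \tag{1}$$
For each of the $2n$ values of $j$ we have $|c_{ij}|\ge|b_i-a_i|-1$. Hence
$$\delta(m)\ge2(|b_i-a_i|-1). \tag{2}$$
We call $u$ *sorted* if $b_1>\dots>b_k$.

In the diagram for $\mathrm{CF}_N$, the curves $\boldsymbol\alpha_r'$ meet only $\boldsymbol\beta_r$. So every generator has exactly $k$ points on $\boldsymbol\beta_1\cap\boldsymbol\beta_2$. We call the generator *inner* if all $k$ of them lie in $Z$, and *outer* otherwise. The points of $\boldsymbol\beta_1\cap\boldsymbol\beta_2$ in $Z$ correspond to the strands with $|b-a|<N$, via $(a,b)\mapsto(b,(b-a)/N)$.

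Let $g$ be inner, and choose an ordering of its $k$ strands. Place the $i$-th strand on $e_i$, and move the other points of $g$ to the nearest points on $\boldsymbol\alpha_1$ and $\boldsymbol\alpha_2$. This gives a basis element $u$. It also gives a triangle class, which is the sum of:

- the $k$ *flat triangles* bounded by the lines $h=h_i$, $t=a_i+Nh$ and $t=b_i$ in the universal cover of $Z$;
- one *thin triangle* for each curve of $\boldsymbol\alpha_1\cup\boldsymbol\alpha_2$, cut from a thin bigon by the relevant $\beta$-curve. It has a vertex at $\theta^-$ for $\boldsymbol\alpha_1$ and at $\theta^+$ for $\boldsymbol\alpha_2$.

For the sorted ordering, we denote these by $u(g)$ and $\psi(g)$. The assignment $g\mapsto u(g)$ is a bijection from the inner generators to the sorted basis elements with $|b_i-a_i|<N$ for all $i$.

**Lemma 4.1.**

(a) *Suppose a triangle class contributes to $\Phi_N(g)$ and vanishes on all outer regions. Then $g$ is inner and the class belongs to an ordering of its strands.*

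(b) *For inner $g$, the class $\psi(g)$ has index zero and an odd number of holomorphic representatives. Its weight is the reduced monomial of $u(g)$. In particular, $\delta_N(g)=\delta(u(g))$.*

*Proof.* (a) The domain has a part in the thin bigons and a part in $Z$. Along each $\alpha$-curve the first part is the thin triangle, since adding a non-zero multiple of the thin periodic domain creates a negative multiplicity.

The second part has its $\beta$-boundary on segments in $Z$. So it joins each point of $g$ on $\boldsymbol\beta_1\cap\boldsymbol\beta_2$ to a point of $\mathbf x_1$ and a point of $\mathbf x_2$ along such segments. Hence $g$ is inner, and $\mathbf x_1$ orders its strands. The domain differs from that of this ordering by a combination of rectangles in the band. So its Euler measure is $d/4$, where $d=|\Theta|$.

By Fact 1.5(b), the source of a holomorphic representative has Euler characteristic $d$. It is a $d$-fold branched cover of the triangle, so it consists of $d$ discs of degree one. The disc through a point of $g$ in $Z$ is supported in $Z$ and has its $\Theta$-boundary on a single $e_i$. It is therefore the flat triangle of that strand on $e_i$.

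(b) Each flat or thin triangle has an odd number of holomorphic representatives, by the Riemann mapping theorem. This count is independent of the almost complex structure, since the support contains no bigon between the three boundary curves. We show that the resulting $d$ discs are disjoint. Fact 1.5(b) then gives $\mu=0$, and the count is odd by the argument in (a).

Only flat triangles can meet. Take the triangle on $e_i$ and the translate by $\ell\in\mathbb Z$ of the triangle on $e_{i'}$, where $i<i'$. Their intersection number is the winding number about the origin of the difference of the two boundary maps. Put
$$\Delta a=a_i-a_{i'}-\ell,\qquad \Delta b=b_i-b_{i'}-\ell.$$
The difference runs along the three lines $h=h_i-h_{i'}$, $t=\Delta a+Nh$ and $t=\Delta b$, none of which contains the origin. Since $h_i>h_{i'}$, these lines enclose the origin only if $\Delta a>0>\Delta b$. But $\Delta a>0$ forces $\ell\le0$, and then $\Delta b>0$ because the ordering is sorted. So all intersection numbers vanish, and the discs are disjoint by positivity of intersections.

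Finally, the multiplicity of $\psi(g)$ at $p_{lj}$ is
$$\sum_{i>l}\max(c_{ij},0)+\sum_{i\le l}\max(-c_{ij},0).$$
For $i<i'$, sortedness and (1) give $c_{ij}\ge c_{i'j}-1$. So no negative $c_{ij}$ precedes a positive $c_{i'j}$. The multiplicity therefore vanishes when $l$ is the last index with $c_{lj}>0$, or when $l=0$ if there is no such index. Thus the weight is reduced. ∎

### 4.2. Gradings

**Lemma 4.2.** *Let $Z'\subset Z$ be a horizontal annulus outside the band, in which $\Lambda_1\cup\Lambda_2$ consists of disjoint vertical segments. Let $g$ and $g'$ be generators with the same number of points above $Z'$. Then applying a Dehn twist in $Z'$ to $\Lambda_1$ does not change $\delta(g)-\delta(g')$.*

*Proof.* Let $\phi$ be a domain from $g$ to $g'$. The core of $Z'$ separates $\Sigma$. By hypothesis, the $\Lambda_1$-boundary of $\phi$ has algebraic intersection zero with it. So on $Z'$ we can write $\phi=\phi_1+\phi_2$, where $\phi_r$ is a combination of strips between $\Lambda_r$-segments.

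Replace $\phi_1$ by its image under the twist. This gives a domain from $g$ to $g'$ in the new diagram, with the same Euler measure, point measures and weight. Now apply Fact 1.5(a). ∎

**Lemma 4.3.** *There is a constant $c$, independent of $N$, such that $\delta_N(g)>2N-c$ for every outer generator $g$ of $\mathrm{CF}_N$.*

*Proof.* Let $N\ge k+3$. In each of the $k+1$ annuli $\nu/N\le h\le(\nu+1)/N$ with $1\le\nu\le k+1$, the curves $\boldsymbol\beta_1$ make one full turn. One of these annuli, $Z_+$, contains no point of $g$. Choose $Z_-$ in the lower half of $Z$ in the same way. Undoing the turns in $Z_\pm$ gives the diagram for $N-1$, and $g$ becomes an outer generator $\bar g$.

Suppose $g$ has $r_+$ points of $\boldsymbol\beta_1\cap\boldsymbol\beta_2$ above $Z_+$ and $r_-$ below $Z_-$. Since $g$ is outer, $r_++r_-\ge1$. By (C), there is an inner generator $g'$ whose strands have lengths $b-a$ as follows: $r_+$ lie in $(N-1,N)$, $r_-$ lie in $(-N,-N+1)$, and the rest lie in $(-1,1)$. Let $\bar g'$ be the corresponding generator for $N-1$. Lemma 4.2 gives
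$$\delta_N(g)-\delta_{N-1}(\bar g)=\delta_N(g')-\delta_{N-1}(\bar g').$$

Passing from $\bar g'$ to $g'$ lengthens $r_++r_-$ strands by one turn and preserves the sorted order. Each extra turn multiplies the weight of the triangle class by at least one of the $X_i$. By Lemma 4.1(b), the right-hand side is therefore at least 2. The claim follows by induction on $N$. ∎

**Lemma 4.4.** *The finite-dimensional vector space $H_*(\mathrm{CF}_N/\mathfrak m)$, graded by $\delta_N$, is independent of $N$.*

*Proof.* The diagram for $N+1$ is obtained from the one for $N$ by twisting $\Lambda_1$ along the two components of $\partial Z$.

The upper component is parallel to $\partial D_1$. Up to an isotopy supported near the upper cap minus $D_1$, the upper twist is thus the twist along $\partial D_1$. That twist fixes $\Lambda_2$, so it changes the diagram only by a diffeomorphism.

The lower component is parallel to $\partial D_2$, which is disjoint from $\Lambda_1$. So the lower twist changes $\Lambda_1$ only by an isotopy supported near the lower cap minus $D_2$.

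We perform the isotopies one at a time. All intermediate diagrams are admissible, because (B) continues to hold in the other cap.

Neither the isotopies nor the diffeomorphism move a given inner generator $g$ of $\mathrm{CF}_N$. The constant disc at $g$ has index zero and trivial weight. So the continuation equivalences preserve the gradings normalised at $g$. Finally, $\delta_{N+1}(g)=\delta(u(g))=\delta_N(g)$. ∎

### 4.3. A filtration

Put $B=\operatorname{Mor}_{\mathcal A_S}(C_1,C_2)/\mathfrak m$, and let $\bar\Phi_N$ be the reduction of $\Phi_N$ modulo $\mathfrak m$.

**Proposition 4.5.** *There is a constant $c'$, independent of $N$, such that $\bar\Phi_N$ is an isomorphism on homology in degrees at most $2N-c'$.*

*Proof.* **Step 1: an area function.** We use Stiemke's lemma: a linear subspace of $\mathbb R^q$ that contains no non-zero non-negative vector is orthogonal to a strictly positive vector. By Lemma 3.3, we can therefore give the outer regions positive areas so that every triply periodic domain missing the basepoints has area zero. All other regions get area zero.

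We regard a domain on $\Sigma_r$ as a domain on $\Sigma$. To do so, extend its multiplicity at $D_{3-r}$ over the adjacent component of $H_{3-r}\smallsetminus\boldsymbol\alpha_{3-r}$, and extend by zero over the other components.

Form a directed graph whose vertices are the basis elements of $B$ and the generators of $\mathrm{CF}_N$. Its edges are the classes that contribute to the differential of $B$ or to $\bar\Phi_N$. Along any cycle in the underlying undirected graph, the signed sum of the domains has no corners and misses the basepoints. So it has area zero. Hence there is a function $E$ on the vertices that drops along each edge by the area of that edge. In particular, $E(u(g))=E(g)$.

For a basis element $u$, put
$$\omega(u)=\sum_i(k+1-i)\,b_i,\qquad \lambda(u)=(E(u),\omega(u)),$$
and order the values of $\lambda$ lexicographically.

**Step 2: the differential does not increase $\lambda$.** A class that contributes to the differential of $B$ and preserves $E$ is supported in the band. By Fact 1.5(c), it is an empty rectangle between two circles $e_i$ and $e_{i'}$ with $i<i'$. Let $w$ be its width. There are three cases.

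- Post-composition with a rectangle for $T_2$ replaces $(b_i,b_{i'})$ by $(b_i-w,b_{i'}+w)$. This lowers $\omega$.
- Pre-composition with a rectangle for $T_1$ that meets $\{t=0\}$ exchanges $a_i$ and $a_{i'}$. It replaces $(b_i,b_{i'})$ by $(b_i-1,b_{i'}+1)$, which also lowers $\omega$.
- Pre-composition with any other rectangle for $T_1$ requires $a_i<a_{i'}$. It exchanges these two numbers and fixes all $b_l$.

So the part $\partial_0$ of the differential that preserves $\lambda$ consists of the third kind of rectangle. It preserves the sequence $(b_1,\dots,b_k)$. Thus $(B,\partial_0)=B'\oplus B''$, where $B'$ is spanned by the sorted basis elements and $B''$ by the others.

**Step 3: $B''$ is acyclic.** Fix an unsorted sequence $b$ and an index $i$ with $b_i<b_{i+1}$. Choose numbers $v_1\ge\dots\ge v_k$ that are distinct except for $v_i=v_{i+1}$. Filter the summand of $B''$ belonging to $b$ by $\sum_l v_la_l$. Every term of $\partial_0$ strictly increases this quantity, except for the rectangles between $e_i$ and $e_{i+1}$, which preserve it.

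These rectangles are empty. They pair each basis element that has $a_i<a_{i+1}$ with the one obtained by exchanging $a_i$ and $a_{i+1}$. It remains to check that they survive modulo $\mathfrak m$.

Such a rectangle multiplies $m$ by the variables $p_{ij}$ with $a_i<t_j<a_{i+1}$. The product is divisible by $U_j$ only if $m_{ij}$ is the unique zero among $m_{0j},\dots,m_{kj}$. This would require $c_{ij}\ge1$ and $c_{i+1,j}\le-1$. But (1) gives
$$c_{ij}-c_{i+1,j}=\lfloor b_i-t_j\rfloor-\lfloor b_{i+1}-t_j\rfloor+1\le1 .$$
So the product is reduced. The associated graded complex is a direct sum of acyclic pairs, and $B''$ is acyclic.

**Step 4: the leading term.** Lemma 1.2 gives a quasi-isomorphism $\pi\colon B\to B'$.

Let $g$ be inner. By Lemma 4.1, $u(g)$ occurs in $\bar\Phi_N(g)$ with coefficient 1. Every other term either has smaller $E$ or comes from another ordering of the same strands. In the second case it has smaller $\omega$, by the rearrangement inequality. Hence
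$$\pi\bar\Phi_N(g)=u(g)+\text{terms with smaller }\lambda .$$

By (2) and Lemma 4.3, there is a constant $c''$, independent of $N$, with the following property. In degrees at most $2N-c''$, all generators of $\mathrm{CF}_N$ are inner and all basis elements have $|b_i-a_i|<N$ for all $i$. In these degrees, $g\mapsto u(g)$ is a bijection between the bases of $\mathrm{CF}_N/\mathfrak m$ and $B'$. So $\pi\bar\Phi_N$ is unitriangular there, and hence bijective. Take $c'=c''+1$. ∎

*Proof of Theorem 3.1.* By Lemma 4.4, the homology of $\mathrm{CF}_N/\mathfrak m$ vanishes above a degree that does not depend on $N$. Letting $N$ tend to infinity in Proposition 4.5 shows that $H_*(B)$ vanishes above the same degree. So $\bar\Phi_N$ is a quasi-isomorphism for large $N$. By Lemma 1.1, $\Phi_N$ is then a homotopy equivalence. By Lemma 3.2, its source is $\mathrm{CFT}^-(T)$. ∎

## 5. Applications

### 5.1. The usual link Floer complex

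In the situation of Theorem 0.2, let $\ell$ be the number of components of $L$ that meet $S$. The basepoints along each component alternate between the two types $w$ and $z$. Let $\mathcal R$ be the quotient of $R$ in which variables of the same type on the same component are identified.

**Corollary 5.1.** *Over $\mathcal R$, the complex $\operatorname{Mor}_{\mathcal A_S}(\mathrm{CFT}^-(T_1),\mathrm{CFT}^-(T_2))$ is homotopy equivalent to a direct sum of $2^{n-\ell}$ shifted copies of the link Floer complex of $L$ with two basepoints on each component.*

*Proof.* Adding a pair of basepoints $w,z$ next to $w',z'$ replaces the link Floer complex by two shifted copies of itself. These are joined in the two directions by $U_w+U_{w'}$ and $V_z+V_{z'}$ [Ze4]. Both maps vanish over $\mathcal R$. There are $n-\ell$ additional pairs, so the claim follows from Theorem 3.1. ∎

**Example 5.2.** Let $T$ be the trivial 4-ended tangle joining $t_1$ to $t_2$ and $t_3$ to $t_4$. Its invariant has two generators, joined in the two directions by
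$$f=p_1p_2+q_3q_4\qquad\text{and}\qquad f'=p_3p_4+q_1q_2 .$$
Since $f$ and $f'$ are coprime, the homology of its endomorphism complex is the image of $\iota_s\mathcal A_S\iota_s$ in $P_S/(f,f')$. In this quotient $X_0=X_1=U_1U_2=U_3U_4$, and the image is
$$\mathbb F[U_1,\dots,U_4]/(U_1U_2+U_3U_4).$$
This is the homology of $\mathrm{CFL}^-$ of the two-component unlink, as Theorem 3.1 predicts.

### 5.2. Conway mutation

In this subsection, all tangles consist of two arcs in $B^3$ and have the same four oriented ends. Write $\langle A,B\rangle$ for the link in $S^3$ formed by $B$ and the reversed mirror of $A$. Write $-K$ for the reversed mirror of a knot $K$. Then $\langle B,A\rangle=-\langle A,B\rangle$.

**Lemma 5.3.** *Let $A_i$, for $i\in\mathbb Z/4$, be tangles such that each $\langle A_i,A_{i+1}\rangle$ is a knot. Then the connected sum of these four knots bounds a smooth oriented surface of genus one in $B^4$.*

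*Proof.* Write $S^4=(S^2\times D^2)\cup(B^3\times\partial D^2)$. Choose four disjoint arcs $I_1,\dots,I_4$ in cyclic order on $\partial D^2$. The subset
$$(S^2\times D^2)\cup\bigcup_i(B^3\times I_i)$$
is the complement of four open balls in $S^4$. It contains the surface
$$G=(\{\text{four ends}\}\times D^2)\cup\bigcup_i(A_i\times I_i).$$
This surface is orientable, because the tangles have the same oriented ends. With a suitable orientation, its boundary over the gap between $I_i$ and $I_{i+1}$ is $\langle A_i,A_{i+1}\rangle$.

Each of these four knots meets all four discs, so $G$ is connected. It consists of four discs and eight bands, so $\chi(G)=-4$. It has four boundary components, and hence genus one.

Now remove neighbourhoods of three disjoint arcs in $G$ that join its boundary components. The ambient manifold becomes $B^4$, and the boundary of the surface becomes the connected sum. ∎

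Let $\rho$ be one of the three rotations by $\pi$ that define Conway mutation. It either preserves the orientations of all four ends or reverses all of them. Let $\dagger$ denote the identity in the first case and reversal of string orientation in the second. Put $A^\rho=\rho(A)^\dagger$. Mutant knots are then of the form $K=\langle A,B\rangle$ and $K'=\langle A,B^\rho\rangle$.

**Theorem 5.4.** *If $K$ and $K'$ are Conway mutant knots, then*
$$g_4\big(K\,\#\,K^\dagger\,\#-K'\,\#-K'^\dagger\big)\le1 .$$
*Consequently, let $\phi$ be a real-valued homomorphism on the smooth concordance group with $|\phi|\le g_4$ and $\phi(J^\dagger)=\phi(J)$ for all knots $J$. Then $|\phi(K)-\phi(K')|\le\frac12$. In particular, $\tau(K)=\tau(K')$ and $\upsilon(K)=\upsilon(K')$.*

*Proof.* The rotation $\rho$ extends to an orientation-preserving diffeomorphism of the double of $B^3$. Hence $\langle A^\rho,B^\rho\rangle=K^\dagger$ and $\langle A^\rho,B\rangle=K'^\dagger$. Apply Lemma 5.3 to the tangles $A,B,A^\rho,B^\rho$. The four knots are $K$, $-K'^\dagger$, $K^\dagger$ and $-K'$, which proves the genus bound.

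It follows that $|2\phi(K)-2\phi(K')|\le1$. If $\phi$ takes integer values, then $\phi(K)=\phi(K')$. Both $\tau$ and $\upsilon$ are integer-valued concordance homomorphisms that are bounded by $g_4$ and independent of the string orientation [OS3, OSS]. ∎

**Remark 5.5.** The genus bound is sharp. The Conway knot is obtained from a slice knot by a mutation with $\dagger$ the identity [Pi], and it has infinite order in the concordance group [DKLT, GP].
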